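\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}

\title{Power growth of weak type constants for maximal averages over high-dimensional cubes and $\ell^q$ balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer two questions about the best constant in the weak type $(1,1)$ inequality for the centered maximal operator over $\ell^q$ balls in $\R^n$. For cubes, a lattice with suitably chosen unequal spacings gives the lower bound $c\sqrt n$, so the order $n^{1/4}$ obtained by Iakovlev and Str\"omberg is not the true one. We then show that for every fixed $2<q<\infty$ and every $\varepsilon>0$ the constant is at least $c_{q,\varepsilon}n^{1/6-\varepsilon}$. Hence the weak type constants grow like a power of the dimension for all $q>2$, although the same operators are bounded on $L^p$, $p>1$, uniformly in $n$. Both examples are products of independent factors whose variables are dilated so that each factor acts at a prescribed radius.
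\end{abstract}

\section{Introduction}

The Hardy--Littlewood maximal theorem states that centered averages over the dilates of a symmetric convex body satisfy a weak type $(1,1)$ inequality. The usual covering argument gives a constant that is exponential in the dimension, and finding the real dependence on the dimension is a long-standing problem. Let $B_q^n$ be the unit ball of $\ell^q$ in $\R^n$, put
\[
 M_{q,n}f(x)=\sup_{t>0}\frac1{|tB_q^n|}\int_{x+tB_q^n}|f(y)|\,dy,
\]
and let $\Theta_{q,n}$ be the least constant for which
\[
 \lambda\,\bigl|\{M_{q,n}f>\lambda\}\bigr|\le\Theta_{q,n}\|f\|_1
 \qquad(f\in L^1(\R^n),\ \lambda>0).
\]

Stein and Str\"omberg \cite{SS} proved the upper bound $Cn\log n$ for every symmetric convex body and $Cn$ for the Euclidean ball, and they raised the question of a bound independent of $n$. The Euclidean estimate was recently lowered to $C\sqrt n\log n$ by Spector and Stockdale \cite{SpS}; further results on that case are in \cite{LDT}. On $L^p$ with $p>1$ the dimension plays no role: $M_{q,n}$ is bounded uniformly in $n$, by M\"uller \cite{Muller} for $q<\infty$ and by Bourgain \cite{Bourgain} for $q=\infty$. At the endpoint, Aldaz \cite{Aldaz} discovered that the constants $\Theta_{\infty,n}$ for cubes are unbounded. Aubrun \cite{Aubrun} gave the lower bound $(\log n)^{1-o(1)}$, and Iakovlev and Str\"omberg \cite{IS} improved it to $cn^{1/4}$. These three papers test the operator on the integer lattice; see \cite{DGM} for a survey.

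Two questions remain after this work. Question 1 is whether $n^{1/4}$ is the true order of growth for cubes. Question 2 is whether power growth is peculiar to the cube, or occurs also for the smooth balls $B_q^n$ with $q$ fixed and finite. The lattice argument does not address the second question, because it relies on the jumps that occur when a flat face of the cube crosses a hyperplane of lattice points.

For Question 1, we prove in Section~2 that
\[
 \Theta_{\infty,n}\ge c\sqrt n .
\]
For Question 2, we prove in Section~3 that
\[
 \Theta_{q,n}\ge c_{q,\varepsilon}\,n^{1/6-\varepsilon}
 \qquad(2<q<\infty,\ \varepsilon>0).
\]
In particular, for every $q>2$ there is no bound independent of the dimension, and not even a polylogarithmic one. We do not determine the exact order of growth in either case, and we prove nothing for $q\le2$.

The examples share their product form and their rescaling of the variables with the counterexample of Sun, Lu and Zu \cite{SLZ}, who refined a construction of Aleman, Olsen and Saksman \cite{AOS} to disprove radial convergence in the infinite polydisc. Their function is a product over independent blocks of variables, and each variable is replaced by one of its powers. This substitution keeps the boundary distribution of a factor but moves the radius at which the factor is large, so that these radii can be arranged as required. Mean and variance estimates for the blocks, together with a finite grid of radii, complete their argument. In our problem all coordinates share one radius. We use the freedom to dilate each variable in order to keep a single global quantity constant while that radius runs through an interval.

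For cubes, this quantity is the entropy of the averaged lattice measure, and the dilations place the radii at which neighboring intervals begin to overlap. For finite $q$, the dilations place the zeros of a Fourier transform, and the quantity kept constant is the signal strength of a planted spin model on a sparse random graph. Just below its detection threshold, such a model is close to the uniform measure but very sensitive to the radius. The model is a variant of the labelled stochastic block model of \cite{HLM}. Its analysis by a second moment and by counts of cycles comes from the work of Aizenman, Lebowitz and Ruelle \cite{ALR} on spin glasses and of Mossel, Neeman and Sly \cite{MNS} on planted partitions; signed cycles were used in the latter setting by Banerjee \cite{Banerjee}. We prove all the estimates for this model that we need.

We now fix notation. Let $\varphi_q(x)=e^{-|x|^q}/(2\Gamma(1+1/q))$ for $q<\infty$ and $\varphi_\infty=\one_{[-1/2,1/2]}$. These are probability densities on $\R$, and we write $\widehat\varphi_q(\xi)=\int\varphi_q(x)e^{-i\xi x}\,dx$ and
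\[
 \Phi_t(x)=t^{-n}\prod_{i=1}^n\varphi_q(x_i/t)\qquad(x\in\R^n,\ t>0).
\]
A \emph{torus} is a group $\prod_{i=1}^n\R/\delta_i\Z$ with arbitrary periods $\delta_i>0$, and $m$ is its normalized Haar measure. If $\mu$ is a probability measure on a torus, $\Phi_t*\mu$ is the density, with respect to $m$, of the convolution of $\mu$ with the image of $\Phi_t(x)\,dx$. We write $x_+=\max\{x,0\}$. Positive constants $c,C$ may vary between occurrences. They are absolute in Section~2, while in Section~3 they may depend on $q$ and on an auxiliary integer $r$. The notation $A\asymp B$ stands for $cB\le A\le CB$. Since $\Theta_{q,n}\ge1$, we may always assume that $n$ is large.

\section{Question 1: a square-root lower bound for cubes}

Our aim in this section is the following estimate.

\begin{theorem}\label{thm:cube}
There is an absolute constant $c>0$ such that $\Theta_{\infty,n}\ge c\sqrt n$ for every $n\ge1$.
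\end{theorem}

We average a lattice measure over cubes of side $s$ and obtain probability densities $u_s$ on a torus. The spacings are chosen so that one and the same height $\lambda$ is typical for all $s$ in a fixed interval. Each $u_s$ then carries a mass of order $n^{-1/2}$ near height $\lambda$, and the corresponding sets are almost disjoint once the sides differ by a large multiple of $1/n$. Adding the contributions of about $n$ sides gives the theorem.

\subsection{Reduction to a torus}

The first lemma is a standard transference statement. It holds for all $q$ and will be used again in Section~3.

\begin{lemma}\label{lem:torus}
Let $1\le q\le\infty$, let $\mu$ be a probability measure on an $n$-dimensional torus, and let $S\subset(0,\infty)$ be finite. Then
\[
 m\Bigl(\max_{t\in S}\Phi_t*\mu>\lambda\Bigr)\le\frac{\Theta_{q,n}}{\lambda}
 \qquad(\lambda>0).
\]
\end{lemma}

\begin{proof}
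The kernel $\Phi_t$ is a non-increasing function of $\|x\|_q$ with integral $1$. It is therefore an average of normalized indicator functions of centered $\ell^q$ balls, and $\Phi_t*g\le M_{q,n}g$ for every $g\ge0$ on $\R^n$.

Suppose first that $\mu$ has a bounded density $f$. View $f$ as a periodic function on $\R^n$ and put $f_R=f\one_{[-R,R]^n}$. Given $0<\varepsilon<\lambda$, there is $R_0$ such that $\Phi_t*f_R\ge\Phi_t*f-\varepsilon$ on $[-R+R_0,R-R_0]^n$ for all $t\in S$ and $R>R_0$. Apply the weak type inequality to $f_R$ at height $\lambda-\varepsilon$ and divide by $(2R)^n$. Letting $R\to\infty$ and then $\varepsilon\to0$ gives the assertion.

For general $\mu$, convolve with an approximate identity consisting of bounded functions. The resulting densities converge to $\Phi_t*\mu$ in $L^1(m)$, and hence almost everywhere along a subsequence. Fatou's lemma finishes the proof.
\end{proof}

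\subsection{Construction of \texorpdfstring{$u_s$}{u(s)} and the spacings}

For the rest of this section $q=\infty$. Put
\begin{equation}\label{eq:spacing}
 \delta(\tau)=\max\{1,4^\tau/e\}\quad(0\le\tau\le1),
 \qquad \delta_i=\delta(i/n)\quad(1\le i\le n).
\end{equation}
Thus $1\le\delta_i\le4/e$, and $\delta_i=1$ for $i\le n/2$. Let $\mu$ be the unit mass at the origin of $\prod_i\R/\delta_i\Z$. We consider sides $s$ in the interval $I=[1.1,1.4]$, which is contained in $(1,4/e)$. Let $N_{i,s}(x_i)$ be the number of points of $\delta_i\Z$ in $[x_i-s/2,x_i+s/2]$. Then
\[
 u_s:=\Phi_s*\mu=\prod_{i=1}^nu_{i,s}(x_i),
 \qquad u_{i,s}=\frac{\delta_i}{s}N_{i,s}.
\]

Write $\PP_s$ and $\E_s$ for probability and expectation under the product measure $u_s\,dm$. If $\delta_i\ge s$, then $N_{i,s}=1$ almost surely under $\PP_s$. If $\delta_i<s$, then $s<2\delta_i$, so $N_{i,s}\in\{1,2\}$, and
\begin{equation}\label{eq:two}
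 m(N_{i,s}=2)=\frac{s-\delta_i}{\delta_i},
 \qquad
 \PP_s(N_{i,s}=2)=2\Bigl(1-\frac{\delta_i}{s}\Bigr).
\end{equation}
The choice \eqref{eq:spacing} is made for the sake of the next statement.

\begin{proposition}\label{prop:mean}
There is an absolute constant $H$ such that, for all $s\in I$,
\[
 |\E_s\log u_s-nH|\le C,
 \qquad
 \operatorname{Var}_{\PP_s}(\log u_s)\asymp n .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:two}, $\E_s\log u_{i,s}=h(s,\delta_i)$, where
\[
 h(s,\delta)=\log\frac\delta s+(\log4)\Bigl(1-\frac\delta s\Bigr)_+ .
\]
The function $\tau\mapsto h(s,\delta(\tau))$ is Lipschitz, uniformly for $s\in I$. Hence $\E_s\log u_s$ differs by at most $C$ from $nH(s)$, where $H(s)=\int_0^1h(s,\delta(\tau))\,d\tau$.

For $1<s<4/e$, the inequality $\delta(\tau)<s$ means $\tau<\tau_s:=(1+\log s)/\log4$, and
\[
 \int_0^{\tau_s}\delta(\tau)\,d\tau=\frac1{\log4}+\frac{s-1}{\log4}=\frac s{\log4}.
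\]
Consequently
\[
 H'(s)=-\frac1s+\frac{\log4}{s^2}\int_0^{\tau_s}\delta(\tau)\,d\tau=0,
\]
so $H(s)$ is constant on $I$.

Under $\PP_s$, the variables $\log u_{i,s}$ are independent, and each takes at most two values, which differ by $\log2$. For $i\le n/2$, the larger value has probability $2(1-1/s)\in[2/11,4/7]$. This proves the variance estimate.
\end{proof}

\subsection{Level set estimates and the grid of sides}

We use the Berry--Esseen theorem in the following form \cite[Chapter~XVI, Section~5]{Feller}. If $\xi_1,\dots,\xi_n$ are independent, $|\xi_i-\E\xi_i|\le1$, and their sum has variance $\sigma^2>0$, then the distribution function of the sum differs by at most $C/\sigma$ from the normal distribution function with the same mean and variance.

For a constant $A>0$, define
\[
 E_s=\{x:\ e^{nH-A}\le u_s(x)\le e^{nH+A}\}.
\]

\begin{proposition}\label{prop:levels}
There is an absolute constant $A$ such that, for all large $n$ and all $s<s'$ in $I$,
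\begin{align}
 m(E_s)&\ge c\,e^{-nH}n^{-1/2},\label{eq:sing}\\
 m(E_s\cap E_{s'})&\le C\,e^{-nH}n^{-1/2}e^{-cn(s'-s)}.\label{eq:doub}
\end{align}
The bound \eqref{eq:sing} holds for every $s\in I$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:mean} and the Berry--Esseen theorem give $\PP_s(E_s)\ge(cA-C)n^{-1/2}$ for each fixed $A$ and all large $n$. Fix $A$ so that $cA-C\ge1$. Since $u_s\le e^{nH+A}$ on $E_s$, we obtain \eqref{eq:sing}.To prove \eqref{eq:doub}, put $Z=\int\sqrt{u_su_{s'}}\,dm$ and consider the product probability measure $d\mathbb Q=Z^{-1}\sqrt{u_su_{s'}}\,dm$. Then
\begin{equation}\label{eq:tilt}
 m(E_s\cap E_{s'})\le e^{A-nH}Z\,\mathbb Q(E_s).
\end{equation}
Let $i\le n/2$. On a set of measure $s'-s$ we have $u_{i,s}=1/s$ and $u_{i,s'}=2/s'$, and $\sqrt{2/s'}-\sqrt{1/s}\ge\sqrt{2/1.4}-1>0$. Therefore
\[
 \int\sqrt{u_{i,s}u_{i,s'}}\,dm
 =1-\frac12\int\bigl(\sqrt{u_{i,s}}-\sqrt{u_{i,s'}}\bigr)^2dm
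 \le1-c(s'-s).
\]
For the other indices this integral is at most $1$. Hence $Z\le e^{-cn(s'-s)}$.

For $i\le n/2$, the $i$th factor of $\mathbb Q$ has a density between two positive absolute constants, and $m(N_{i,s}=2)=s-1\in[0.1,0.4]$. Thus $\sum_{i\le n/2}(N_{i,s}-1)$ is binomial under $\mathbb Q$, with success probability in $[c,1-c]$, and it takes any given value with probability at most $Cn^{-1/2}$. Once the remaining coordinates are fixed, the event $E_s$ allows at most $1+2A/\log2$ values of this sum. So $\mathbb Q(E_s)\le Cn^{-1/2}$, and \eqref{eq:doub} follows from \eqref{eq:tilt}.
\end{proof}

Let $S$ consist of the points $1.1+jD/n$, $j\ge0$, that lie in $I$, where $D$ is a constant. Then $|S|\ge0.3\,n/D$. By the Bonferroni inequality and Proposition~\ref{prop:levels},
\[
 m\Bigl(\bigcup_{s\in S}E_s\Bigr)
 \ge|S|\,e^{-nH}n^{-1/2}\Bigl(c-C\sum_{l\ge1}e^{-cDl}\Bigr).
\]
Fix $D$ so large that the last factor is at least $c/2$. On the union, $\max_{s\in S}u_s$ exceeds $\lambda=e^{nH-A}/2$. Lemma~\ref{lem:torus} now gives
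\[
 \Theta_{\infty,n}\ge\lambda\,m\Bigl(\bigcup_{s\in S}E_s\Bigr)\ge c\sqrt n,
\]
which is Theorem~\ref{thm:cube}.

\section{Question 2: power growth for \texorpdfstring{$\ell^q$}{lq} balls}

From now on $2<q<\infty$ is fixed, and we write $\varphi=\varphi_q$.

\subsection{Choice of the frequencies}

The function $\widehat\varphi$ is entire, even, and real on $\R$. The hypothesis $q>2$ enters through the classical fact that it has a positive zero. Indeed, $\widehat\varphi$ is integrable because $\varphi$ and $\varphi''$ are. If it were nonnegative, then
\[
 \frac1{2\pi}\int\widehat\varphi(\xi)\,\frac{1-\cos x\xi}{x^2}\,d\xi
 =\frac{\varphi(0)-\varphi(x)}{x^2}\longrightarrow0\qquad(x\to0)
\]
and Fatou's lemma would give $\int\xi^2\widehat\varphi(\xi)\,d\xi=0$, which is impossible. So $\widehat\varphi$ changes sign. We fix a zero $\xi_0>0$ and denote its order by $\nu$.

Let $\mathcal A$ be the set of functions
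\[
 a(t)=\prod_{l=1}^w\widehat\varphi(k_lt),\qquad w\ge1,\quad k_1,\dots,k_w>0.
\]
Such a function is the factor by which convolution with $\Phi_t$ multiplies $\cos(k_1x_1+\dots+k_wx_w)$. The next lemma combines several of them into a vector that moves with nonzero speed while its length stays almost constant.

\begin{lemma}\label{lem:frequencies}
For every integer $r\ge2$ there are $a_1,\dots,a_J\in\mathcal A$ and $c_1,\dots,c_J>0$ with $\sum_jc_j\le1$ such that the curve $b(t)=(c_ja_j(t))_{j=1}^J$ in Euclidean space $\R^J$ satisfies
\[
 b(1)\ne0,\qquad b'(1)\ne0,\qquad
 |b(t)|^2=|b(1)|^2+O(|t-1|^r)\quad(t\to1).
\]
\end{lemma}

\begin{proof}
For $a\in\mathcal A$, let $V(a)\in\R^{r-1}$ be the vector of derivatives $(a^2)^{(i)}(1)$, $1\le i\le r-1$. We claim that the convex cone generated by these vectors is all of $\R^{r-1}$. If it is not, then it lies in a closed half-space bounded by a hyperplane through the origin. So there are $h\le r-1$ and real numbers $\lambda_1,\dots,\lambda_h$, with $\lambda_h\ne0$, such that
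\begin{equation}\label{eq:halfspace}
 \sum_{i=1}^h\lambda_i\,(a^2)^{(i)}(1)\ge0\qquad(a\in\mathcal A).
\end{equation}

Let $P(z)=\prod_{l=1}^w(z-y_l)$ have real roots. For small $\varepsilon>0$, let $a_\varepsilon\in\mathcal A$ have the frequencies $k_l=\xi_0/(1+\varepsilon y_l)$. We have
\[
 k_l(1+\varepsilon z)=\xi_0+\frac{\varepsilon\xi_0(z-y_l)}{1+\varepsilon y_l}.
\]
Hence, for some $\kappa>0$,
\[
 \varepsilon^{-2\nu w}a_\varepsilon(1+\varepsilon z)^2\longrightarrow\kappa P(z)^{2\nu}
 \qquad(\varepsilon\to0)
\]
locally uniformly in $\mathbb C$. Apply \eqref{eq:halfspace} to $a_\varepsilon$, multiply by $\varepsilon^{h-2\nu w}$, and let $\varepsilon\to0$. Only the term $i=h$ survives, and we get $\lambda_h(P^{2\nu})^{(h)}(0)\ge0$. Translating the roots gives the same inequality at every real point.

The sine function is a locally uniform limit of real polynomials with only real roots. It follows that $\lambda_h(\sin^{2\nu})^{(h)}\ge0$ on $\R$. But this is a periodic function with mean zero which does not vanish identically. The contradiction proves the claim.

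Choose $k>0$ with $\widehat\varphi(k)\widehat\varphi'(k)\ne0$ and put $a_1(t)=\widehat\varphi(kt)$. By the claim, there are $a_2,\dots,a_J\in\mathcal A$ and $\pi_2,\dots,\pi_J>0$ such that $V(a_1)+\sum_{j\ge2}\pi_jV(a_j)=0$. Put $\pi_1=1$ and $c_j=\eta\sqrt{\pi_j}$, with $\eta>0$ small. The derivatives of $|b|^2$ of orders $1,\dots,r-1$ vanish at $1$, and the first coordinates of $b(1)$ and $b'(1)$ are nonzero.
\end{proof}

We can now state the answer to Question 2.

\begin{theorem}\label{thm:lq}
Let $2<q<\infty$ and $\varepsilon>0$. There is $c_{q,\varepsilon}>0$ such that $\Theta_{q,n}\ge c_{q,\varepsilon}\,n^{1/6-\varepsilon}$ for every $n\ge1$.
\end{theorem}

The proof occupies the remaining subsections. For a large integer $L$, we construct one block in about $L^3$ variables. Its averages $u_t$ have second moment at most $\sqrt L$, and any two of them are at a fixed positive Hellinger distance when their radii differ by a large multiple of $L^{-1/2}$. A product of about $\log L$ independent blocks makes these averages almost mutually singular. Their maximum then has a large integral, and essentially only $O(\log^2L)$ dyadic heights contribute to it.

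\subsection{Construction of one block}

Fix $r\ge3$ and the objects given by Lemma~\ref{lem:frequencies}. Write $a_j(t)=\prod_{l=1}^{w_j}\widehat\varphi(k_{j,l}t)$ and $w=w_1+\dots+w_J$. For a large integer $L$, set
\[
 N=32L^3,\qquad d=\frac{2(1-2/L)}{|b(1)|^2},\qquad
 \rho(t,s)=\frac d2\,\langle b(t),b(s)\rangle .
\]
Then $1\le d\le C$ and $\rho(1,1)=1-2/L$. By Lemma~\ref{lem:frequencies}, there are $c_0,c_*>0$, independent of $L$, such that on the interval $I=[1,1+c_0L^{-1/r}]$,
\begin{equation}\label{eq:rho}
 1-\frac3L\le\rho(t,t)\le1-\frac1L,
 \qquad
 0\le\rho(t,s)\le1-c_*(t-s)^2
 \qquad(t,s\in I).
\end{equation}
For the last inequality, use $2\langle b(t),b(s)\rangle=|b(t)|^2+|b(s)|^2-|b(t)-b(s)|^2$ and the bound $|b(t)-b(s)|\ge c|t-s|$ near $1$.

Form a random graph on $\{1,\dots,N\}$ by declaring each unordered pair $e$ of distinct vertices to be an edge with probability $d/N$, independently. To each edge $e$ assign $w$ variables
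\[
 x_{e,j,l}\in\R/(2\pi/k_{j,l})\Z\qquad(1\le j\le J,\ 1\le l\le w_j),
\]
and put $\theta_{e,j}=\sum_lk_{j,l}x_{e,j,l}$. All these variables together form a torus. Under its Haar measure, the phases $\theta_{e,j}$ are independent and uniformly distributed modulo $2\pi$. If $e$ is an edge, define
\[
 X_e=\sum_{j=1}^Jc_j\cos\theta_{e,j},
 \qquad
 Y_e(t)=\sum_{j=1}^Jc_ja_j(t)\cos\theta_{e,j}.
\]
If $e$ is not an edge, put $X_e=Y_e(t)=0$. For $v\in\{-1,1\}^N$ and $e=\{i,i'\}$, write $v_e=v_iv_{i'}$. The block function is
\[
 f=2^{-N}\sum_{v\in\{-1,1\}^N}\ \prod_e(1+v_eX_e).
\]
Since $|X_e|\le1$, it is a probability density on the torus, for every realization of the graph. Different edges involve different variables, so
\begin{equation}\label{eq:ut}
 u_t:=\Phi_t*f=2^{-N}\sum_{v\in\{-1,1\}^N}\ \prod_e\bigl(1+v_eY_e(t)\bigr).
\end{equation}

Let $\E$ denote integration over the torus followed by expectation over the graph, and write $\E_sG=\E(Gu_s)$. Under $\E$, the random functions $Y_e(\cdot)$ are independent, each has the same distribution as its negative, and
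\begin{equation}\label{eq:cov}
 \E\,Y_e(t)Y_e(s)=\frac{\rho(t,s)}N .
\end{equation}

\subsection{Block estimates}

\begin{proposition}\label{prop:second}
For every $t\in I$, one has $\E u_t^2\le\sqrt L$.
\end{proposition}

\begin{proof}
Write $\rho=\rho(t,t)$, and let $g$ be a standard Gaussian variable. Square \eqref{eq:ut}, use \eqref{eq:cov}, and let $\sigma$ be the coordinatewise product of the two sign vectors. Since $\sum_e\sigma_e\le\frac12(\sum_i\sigma_i)^2$, we obtain
\begin{align*}
 \E u_t^2
 &=2^{-N}\sum_\sigma\prod_e\Bigl(1+\frac{\rho\,\sigma_e}N\Bigr)
 \le2^{-N}\sum_\sigma\exp\Bigl(\frac\rho{2N}\Bigl(\sum_i\sigma_i\Bigr)^2\Bigr)\\
 &=\E\cosh^N\bigl(g\sqrt{\rho/N}\bigr)
 \le\E e^{\rho g^2/2}=(1-\rho)^{-1/2}.
\end{align*}
The last quantity is at most $\sqrt L$ by \eqref{eq:rho}.
\end{proof}

To separate different radii, we use long cycles. Let $\mathcal C$ be the set of simple cycles of the complete graph on $\{1,\dots,N\}$ whose length lies in $(L,2L]$. We regard a cycle $\gamma$ as a set of $|\gamma|$ pairs. Fix $t\in I$ and put
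\[
 Y_\gamma=\prod_{e\in\gamma}Y_e(t),\qquad F=\sum_{\gamma\in\mathcal C}Y_\gamma .
\]

\begin{proposition}\label{prop:cycles}
For all large $L$ and all $s\in I$,
\[
 \E_tF\ge\frac{e^{-7}}8,\qquad
 \E_sF\le\frac12e^{-c_*L(t-s)^2},\qquad
 \E_s(F-\E_sF)^2\le1 .
\]
\end{proposition}

\begin{proof}
Let $A$ and $A'$ be disjoint sets of pairs, and suppose that every vertex has even degree in $A$. Then $\prod_{e\in A}v_e=1$ for every $v$. The odd joint moments of $Y_e(t)$ and $Y_e(s)$ vanish, so \eqref{eq:ut} and \eqref{eq:cov} give
\begin{equation}\label{eq:moments}
 \E_s\Bigl(\prod_{e\in A}Y_e(t)\prod_{e\in A'}Y_e(t)^2\Bigr)
 =\Bigl(\frac{\rho(t,s)}N\Bigr)^{|A|}\Bigl(\frac{\rho(t,t)}N\Bigr)^{|A'|}.
\end{equation}
There are $N(N-1)\cdots(N-k+1)/(2k)$ cycles of length $k$. Therefore
\[
 \E_sF=\sum_{k=L+1}^{2L}\frac{\rho(t,s)^k}{2k}\prod_{i=1}^{k-1}\Bigl(1-\frac iN\Bigr).
\]
The product lies in $[1/2,1]$, and $\sum_{k=L+1}^{2L}1/(2k)$ lies in $[1/4,1/2]$. Also $(1-3/L)^{2L}\ge e^{-7}$ for large $L$. The first two assertions now follow from \eqref{eq:rho}.

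For the variance, apply \eqref{eq:moments} with $A=\gamma\mathbin\triangle\gamma'$ and $A'=\gamma\cap\gamma'$. Under $\E_s$, the covariance of $Y_\gamma$ and $Y_{\gamma'}$ vanishes if the two cycles have no pair in common, and it is at most $N^{-|\gamma\cup\gamma'|}$ otherwise. Thus
\begin{equation}\label{eq:varsum}
 \E_s(F-\E_sF)^2\le\sum_{\gamma\in\mathcal C}N^{-|\gamma|}
 \sum_{\substack{\gamma'\in\mathcal C\\ \gamma'\cap\gamma\ne\emptyset}}N^{-|\gamma'\setminus\gamma|}.
\end{equation}

Fix $\gamma$. The term $\gamma'=\gamma$ contributes $1$ to the inner sum. Any other $\gamma'$ in that sum, traversed in one direction, consists of $j\ge1$ paths contained in $\gamma$, alternating with $j$ paths that use no pair of $\gamma$. A directed path in $\gamma$ is determined by its first vertex, direction and length, which leaves at most $8L^2$ choices. Once these paths have been listed in order, the endpoints of the connecting paths are known. A connecting path has some length $\ell\le2L$ and at most $N^{\ell-1}$ choices of interior vertices, and it contributes the factor $N^{-\ell}$. Hence the inner sum is at most
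\[
 1+\sum_{j\ge1}\Bigl(8L^2\cdot\frac{2L}N\Bigr)^j=2,
\]
because $N=32L^3$. Finally, $\sum_{\gamma\in\mathcal C}N^{-|\gamma|}\le1/2$, so \eqref{eq:varsum} gives the third assertion.
\end{proof}

Fix $D$ such that $\frac12e^{-c_*D^2}\le e^{-7}/16$. Let $t,s\in I$ satisfy $|t-s|\ge DL^{-1/2}$. By Proposition~\ref{prop:cycles}, the difference $\Delta=\E_tF-\E_sF$ is at least $e^{-7}/16$. The function $G=F-\E_sF$ satisfies $\E_sG^2\le1$ and $\E_tG^2\le1+\Delta^2$. The Cauchy--Schwarz inequality gives
\[
 \Delta^2=\bigl(\E\,G(u_t-u_s)\bigr)^2
 \le2\,\E\bigl(G^2(u_t+u_s)\bigr)\,\E\bigl(\sqrt{u_t}-\sqrt{u_s}\bigr)^2
 \le(4+2\Delta^2)\,\E\bigl(\sqrt{u_t}-\sqrt{u_s}\bigr)^2 .
\]
Since $\E u_t=\E u_s=1$, there is an absolute constant $\alpha\in(0,1)$ such that
\begin{equation}\label{eq:affinity}
 \E\sqrt{u_tu_s}\le1-\alpha
 \qquad(t,s\in I,\ |t-s|\ge DL^{-1/2}).
\end{equation}

\subsection{The product of the blocks}

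Let $S$ consist of the points $1+jDL^{-1/2}$, $j\ge0$, that lie in $I$. Put
\[
 K=|S|\asymp L^{1/2-1/r},\qquad W=\lceil\alpha^{-1}\log L\rceil .
\]
Take $W$ blocks $f^{(1)},\dots,f^{(W)}$, built from independent graphs and disjoint sets of variables, and let $\E$ now refer to all of them. On the product torus define
\[
 U_t=\Phi_t*\prod_{i=1}^Wf^{(i)}=\prod_{i=1}^Wu_t^{(i)},
 \qquad U^*=\max_{t\in S}U_t .
\]
For large $L$, Proposition~\ref{prop:second} and \eqref{eq:affinity} give
\begin{equation}\label{eq:product}
 \E U_t^2\le L^{W/2},\qquad
 \E\sqrt{U_tU_s}\le(1-\alpha)^W\le\frac1L\le\frac1K
 \qquad(t,s\in S,\ t\ne s).
\end{equation}
Since $U^*\ge\sum_tU_t-\sum_{t<s}\min\{U_t,U_s\}$, it follows that
\begin{equation}\label{eq:lower}
 \E U^*\ge K-\binom K2\frac1K\ge\frac K2 .
\end{equation}

We next bound $\E U^*$ from above, assuming that $n\ge wWdN$. The total number of edges in the $W$ graphs is binomial, with mean and variance at most $WdN/2$. By Chebyshev's inequality, it exceeds $WdN$ with probability at most $2/(WdN)\le1/K$. For every realization of the graphs we have $\int U^*\,dm\le K$. So the exceptional realizations contribute at most $1$ to $\E U^*$.

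For any other realization, the torus has dimension at most $n$. We make the dimension equal to $n$ by adding variables on which no function depends. Put $\Lambda=KL^{W/2}$. Integrating the bound of Lemma~\ref{lem:torus} over $1<\lambda<\Lambda$ gives
\[
 \int\min\{U^*,\Lambda\}\,dm\le1+\Theta_{q,n}\log\Lambda .
\]
Moreover, $U^*\le\min\{U^*,\Lambda\}+\Lambda^{-1}\sum_{t\in S}U_t^2$, and the last term has expectation at most $1$ by \eqref{eq:product}. Together with \eqref{eq:lower}, these estimates yield
\[
 \frac K2\le3+\Theta_{q,n}\log\Lambda .
\]
As $\log\Lambda\le C\log^2L$, we conclude that
\[
 \Theta_{q,n}\ge\frac{c\,L^{1/2-1/r}}{\log^2L}
 \qquad\text{whenever $L$ is large and $n\ge wWdN$.}
\]

Since $wWdN\le CL^3\log L$, every large $n$ admits such an $L$ with $L\asymp(n/\log n)^{1/3}$. Thus
\[
 \Theta_{q,n}\ge\frac{c\,n^{1/6-1/(3r)}}{\log^3n}.
\]
Choosing $r$ with $1/(3r)<\varepsilon$ completes the proof of Theorem~\ref{thm:lq}.

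\begin{remark}
The exponent $1/6$ comes from two sources. The cycle count in Proposition~\ref{prop:cycles} requires $N$ to be of order $L^3$, and cycles of length $L$ distinguish radii at distance $L^{-1/2}$. We do not claim that this exponent is optimal. For $1\le q\le2$, the function $\widehat\varphi_q$ has no real zeros, so the proof of Lemma~\ref{lem:frequencies} does not apply.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ALR}
M.~Aizenman, J.~L. Lebowitz and D.~Ruelle,
\emph{Some rigorous results on the Sherrington--Kirkpatrick spin glass model},
Comm. Math. Phys. \textbf{112} (1987), 3--20.

\bibitem{Aldaz}
J.~M. Aldaz,
\emph{The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity with the dimension},
Ann. of Math. (2) \textbf{173} (2011), 1013--1023.

\bibitem{AOS}
A.~Aleman, J.-F. Olsen and E.~Saksman,
\emph{Fatou and brothers Riesz theorems in the infinite-dimensional polydisc},
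J. Anal. Math. \textbf{137} (2019), 429--447.

\bibitem{Aubrun}
G.~Aubrun,
\emph{Maximal inequality for high-dimensional cubes},
Confluentes Math. \textbf{1} (2009), 169--179.

\bibitem{Banerjee}
D.~Banerjee,
\emph{Contiguity and non-reconstruction results for planted partition models: the dense case},
Electron. J. Probab. \textbf{23} (2018).

\bibitem{Bourgain}
J.~Bourgain,
\emph{On the Hardy--Littlewood maximal function for the cube},
Israel J. Math. \textbf{203} (2014), 275--293.

\bibitem{DGM}
L.~Deleaval, O.~Gu\'edon and B.~Maurey,
\emph{Dimension free bounds for the Hardy--Littlewood maximal operator associated to convex sets},
Ann. Fac. Sci. Toulouse Math. (6) \textbf{27} (2018), 1--198.

\bibitem{Feller}
W.~Feller,
\emph{An Introduction to Probability Theory and Its Applications}, Vol.~II,
2nd ed., Wiley, New York, 1971.

\bibitem{HLM}
S.~Heimlicher, M.~Lelarge and L.~Massouli\'e,
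\emph{Community detection in the labelled stochastic block model},
preprint, 2012.

\bibitem{IS}
A.~S. Iakovlev and J.-O. Str\"omberg,
\emph{Lower bounds for the weak type $(1,1)$ estimate for the maximal function associated to cubes in high dimensions},
Math. Res. Lett. \textbf{20} (2013), 907--918.

\bibitem{LDT}
\emph{The Lebesgue differentiation theorem in infinite dimensions},
preprint, 2026, arXiv:2612.15441.

\bibitem{MNS}
E.~Mossel, J.~Neeman and A.~Sly,
\emph{Reconstruction and estimation in the planted partition model},
Probab. Theory Related Fields \textbf{162} (2015), 431--461.

\bibitem{Muller}
D.~M\"uller,
\emph{A geometric bound for maximal functions associated to convex bodies},
Pacific J. Math. \textbf{142} (1990), 297--312.

\bibitem{SpS}
D.~Spector and C.~B. Stockdale,
\emph{The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$},
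preprint, 2026, arXiv:2609.05377.

\bibitem{SS}
E.~M. Stein and J.-O. Str\"omberg,
\emph{Behavior of maximal functions in $\R^n$ for large $n$},
Ark. Mat. \textbf{21} (1983), 259--269.

\bibitem{SLZ}
J.~Sun, Y.~Lu and C.~Zu,
\emph{Radial convergence and divergence along monotone approaches in the infinite-dimensional polydisc},
preprint, 2026, arXiv:2608.03164.

\end{thebibliography}

\end{document}
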